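\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[]{Uniqueness and lower bounds for\\ truncated travel time data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D$ be a closed symmetric set of pairs of boundary points of a disc. We determine when the travel times measured near $D$, together with the arc length of the boundary, identify every smooth simple metric on the disc. This happens if and only if $D$ meets the graph of every orientation-preserving homeomorphism of the boundary circle. The same condition characterizes uniqueness for the geodesic X-ray transform $R$, and it implies
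$$ \|Rf\|_{L^2(W)} \geq c_1 \exp\left(-c_2 \frac{\|\nabla f\|_{L^2}}{\|f\|_{L^2}}\right)\|f\|_{L^2}$$
for every neighborhood $W$ of $D$. The metrics need not be analytic or close to each other, and $D$ may consist of arbitrarily small disjoint pieces.
\end{abstract}
\maketitle

\section{Introduction and Motivation}

\subsection{Truncated data.} Let $I,J$ be finite intervals, neither of which contains the other. Alaifari, Pierce \& Steinerberger \cite{aps} proved that the Hilbert transform of a function $f\in H^1(I)$ satisfies
\begin{equation}\label{aps}
\|Hf\|_{L^2(J)} \geq c_1 \exp\left(-c_2 \frac{\|f'\|_{L^2(I)}}{\|f\|_{L^2(I)}}\right)\|f\|_{L^2(I)}.
\end{equation}
Their motivation is a basic question of tomography (see \cite{cd}): which incomplete sets of rays determine an object, and how stably? For straight rays in certain configurations, this reduces to the truncated Hilbert transform. We treat the question itself, for arbitrary configurations, and we allow the rays to be bent by the unknown medium.

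Let $M$ be a closed disc. A smooth Riemannian metric $g$ on $M$ is \emph{simple} if $\partial M$ is strictly convex, every geodesic reaches $\partial M$, and there are no conjugate points. Two boundary points $x,y$ are then joined by a unique geodesic. Its length is the \emph{travel time} $d_g(x,y)$. The integral of a function $f$ along it is the \emph{X-ray transform} $R_gf(x,y)$, which is also the linearization of $d_g$ in a conformal class.

\begin{quote}
\textbf{Data sufficiency problem.} For which $D\subset\partial M\times\partial M$ do measurements near $D$ determine $g$ from $d_g$, and $f$ from $R_gf$, whatever the simple metric $g$ is?
\end{quote}

We ask for one set that works for all metrics because sources and receivers have to be placed before the medium is known. Both kinds of data are symmetric in $x$ and $y$, so we always take $D$ to be closed and symmetric.

\subsection{An explicit obstruction.} Let $M$ be a convex Euclidean domain containing a circle in its interior. Abel's inversion formula gives a nonzero radial function whose line integrals vanish except on lines that are almost tangent to the circle. The tangent chords match the points of $\partial M$ by an orientation-preserving homeomorphism, the Poncelet map. A sufficient set $D$ must therefore meet the graph of this map. We will show that this obstruction is the only one, even for the nonlinear problem and for all smooth simple metrics.

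\subsection{Configurations of the data: four examples.}\label{sec:ex} Write $\partial M=\R/\Z$. Cutting $\partial M\times\partial M$ along the diagonal gives the closed annulus of oriented chords
$$\G=\{(x,y)\in\R^2: x\le y\le x+1\}/\Z(1,1),$$
and we also regard $D$ as a subset of $\G$. We use the coordinates
$$ s=x+y\in\R/2\Z,\qquad r=y-x\in[0,1].$$
Reversing a chord sends $(s,r)$ to $(s+1,1-r)$. A \emph{monotone curve} is the image in $\G$ of the graph $r=\varrho(s)$ of a $1$-Lipschitz function $\varrho:\R\to[0,1]$. Along such a curve neither endpoint of the chord moves backwards. We call it a \emph{loop} if $\varrho$ is $2$-periodic. The following elementary lemma is proved in \S\ref{app:loop}.

\begin{lemma}\label{loop}
A closed symmetric set meets every loop if and only if it meets the graph of every orientation-preserving homeomorphism of $\partial M$. A closed subset of $\G$ that contains a monotone curve contains a loop.
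\end{lemma}

We call such a set \emph{blocking}. In the following examples the reversed chords are added.
\begin{enumerate}
\item \emph{One source.} The set $\{x_0\}\times\partial M$ is blocking. For straight rays this configuration is governed by the truncated Hilbert transform.
\item \emph{One view.} The graph of an orientation-reversing homeomorphism is blocking. Parallel chords give limited-angle tomography.
\item \emph{Scattered patches.} For small $\e>0$ and $j\in\Z$, take the segments $\{s=s_j,\ |r-j\e|\le 0.7\e\}\cap\G$, where $s_j=0$ for even $j$ and $s_j=\e/10$ for odd $j$. A monotone curve that misses the even segments hits an odd one. This set is blocking, although its components have diameter $O(\e)$.
\item \emph{Insufficient data.} A set that misses the diagonal, as in the interior problem, is not blocking. Neither is a set in which some boundary point never occurs as an endpoint.
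\end{enumerate}

\subsection{Earlier work.} With complete data on a simple surface, Mukhometov \cite{muk} proved that $R_g$ is injective, and Pestov \& Uhlmann \cite{pu} proved that $d_g$ determines $g$ up to a diffeomorphism fixing the boundary. Krishnan \cite{kri} proved a support theorem for analytic metrics. For smooth metrics in dimension at least three, local results are due to Uhlmann \& Vasy \cite{uv} and Stefanov, Uhlmann \& Vasy \cite{suv}. Local injectivity on smooth surfaces was obtained in the recent preprints \cite{new1,new2}. The second of these also treats lens rigidity and continuation along families of geodesics. We do not use either preprint.

Support theorems of this kind start from geodesics that miss the unknown perturbation and move them continuously through the measured set. They are suited to connected configurations such as Examples 1 and 2, for which we claim no novelty. Our contribution is the complete classification, which includes sets such as Example 3, and the propagation law behind it. To our knowledge neither was known.

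For a single fixed metric, less data can suffice. Following work of Boman \cite{bom}, H\"agg \cite{hag} showed that the Euclidean interior problem for two nested convex sets has a smooth null function exactly when an ellipse fits between them.

\subsection{Questions of regularity.} For analytic metrics, the linear form of our propagation law is what one expects from the microlocal Holmgren theorem \cite[Theorem 8.5.6]{hor1}. That tool is not available for smooth metrics. Approximating the metric by analytic ones does not help, because the problem is in general exponentially ill-posed. We use instead analyticity in the angular variable, which is present for every smooth simple metric.

\textbf{Notation.} Constants $c,C>0$ may change from line to line. We put $t_\pm=\max(\pm t,0)$. For $\zeta,w\in\C^2$ we write $\zeta\cdot w=\zeta_1w_1+\zeta_2w_2$ and $w^2=w\cdot w$. A distribution on $M$ or $\G$ is a continuous functional on the functions that are smooth up to the boundary. We often write $R$ for $R_g$.

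\section{Statement of results}

\subsection{Sufficient sets of data.} Our main result solves the data sufficiency problem.

\begin{thm}\label{thm1}
For a closed symmetric set $D\subset\partial M\times\partial M$ the following are equivalent.
\begin{enumerate}
\item[(a)] $D$ meets the graph of every orientation-preserving homeomorphism of $\partial M$.
\item[(b)] If two simple metrics $g_1,g_2$ induce the same arc length on $\partial M$, and $d_{g_1}=d_{g_2}$ on some neighborhood of $D$, then $g_1=\Phi^*g_2$ for a diffeomorphism $\Phi$ that fixes $\partial M$ pointwise.
\item[(c)] If $g$ is simple, $f\in C^\infty(M)$, and $R_gf=0$ on some neighborhood of $D$, then $f=0$.
\end{enumerate}
If (a) holds, then (c) also holds for distributions $f$. If (a) fails, then (b) and (c) already fail with $g_1=g$ flat.
\end{thm}

\subsection{A propagation law.} Let $g_1,g_2$ be simple metrics inducing the same arc length on $\partial M$. Their \emph{discrepancy set} is the closure in $\G$ of the set of pairs $x\neq y$ at which the differential of $d_{g_1}-d_{g_2}$ is nonzero.

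\begin{thm}\label{thm2}
Every discrepancy set is a union of monotone curves. The same is true of $\supp R_gf$, for every simple metric $g$ and every distribution $f$ on $M$.
\end{thm}

This also gives information when the data are insufficient. For example, a thin family of non-crossing chords between two arcs determines all travel times between these arcs.

\begin{cor}\label{cor}
Let $I,J\subset\partial M$ be disjoint closed arcs and let $\Gamma$ be the graph of an orientation-reversing homeomorphism $I\to J$. If $g_1,g_2$ are as above and $d_{g_1}=d_{g_2}$ near $\Gamma$, then $d_{g_1}=d_{g_2}$ on $I\times J$. Likewise, if $R_gf=0$ near $\Gamma$, then $R_gf=0$ near $I\times J$.
\end{cor}

\subsection{A quantitative result.} An inequality of the form \eqref{aps} holds for every sufficient configuration. We equip $\G$ with the Liouville measure $\omega$ of $g$.

\begin{thm}\label{thm3}
Let $g$ be simple, let $D$ be blocking and let $W$ be an open neighborhood of $D$. Then every nonzero $f\in H^1(M)$ satisfies
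$$ \|R_gf\|_{L^2(W)} \geq c_1 \exp\left(-c_2 \frac{\|\nabla f\|_{L^2(M)}}{\|f\|_{L^2(M)}}\right)\|f\|_{L^2(M)},$$
where $c_1,c_2>0$ depend only on $g$ and $W$.
\end{thm}

The order of the exponent cannot be improved in general. In the Euclidean unit disc, let $W$ consist of the chords at angle less than $\pi/4$ to the $z_1$-axis, and let $f(z)=\cos(\Lambda z_1)e^{-\Lambda|z|^2}$. Then $\|f\|_{L^2}\approx\Lambda^{-1/2}$ and $\|\nabla f\|_{L^2}\approx\Lambda^{1/2}$, while $|Rf|\le Ce^{-\Lambda/8}$ on $W$.

\subsection{A word on the proofs.} A function on $\G$ is a first integral of the geodesic flow, and it has a Fourier series in the direction variable. Testing it against $Rf$ involves only the zeroth Fourier mode. We show that the discrepancy of two metrics gives rise to similar functionals, which involve only the modes $k\le1$. This step needs no linearization. We then test these functionals against Gaussians built from first integrals that are holomorphic in the angle.

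Such first integrals come from \cite{pu,su}, and they are the holomorphic functions on the twistor space of Bohr \& Paternain \cite{bp}. Comparing two metrics through the Hilbert transform in the angle at the boundary goes back to \cite{pu}. Our local argument adapts Sj\"ostrand's proof of Kashiwara's watermelon theorem \cite{sjo} and uses the approximation formula of Baouendi \& Treves \cite{bt}.

\section{Proof of Theorem \ref{thm1}: necessity}

Suppose that a loop $r=\varrho(s)$ misses $D$. We show that (b) and (c) fail.

\textbf{Step 1.} We first simplify the loop. The reversed loop $r=1-\varrho(s+1)$ also misses $D$. Replacing $\varrho$ by the minimum of the two, we may assume $\varrho(s)+\varrho(s+1)\le1$. Next replace $\varrho$ by a mollification of $(1-\e)\varrho+\e/4$. Since $D$ is closed, the new loop still misses $D$ if these changes are small. It is the graph $y=T(x)$ of the lift of a circle diffeomorphism. It lies strictly above $r=0$ and strictly below its reversal, so
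$$ x<T(x)\qquad\mbox{and}\qquad T(T(x))<x+1.$$
In particular the rotation number of $T$ lies in $(0,1/2)$.

We use two standard facts about orientation-preserving circle diffeomorphisms \cite[Chapter I]{mvs}. Morse--Smale maps, which have periodic orbits and only hyperbolic ones, are dense. Two such maps with the same rotation number and the same number of periodic orbits are conjugate by an orientation-preserving homeomorphism. (Match the periodic points in cyclic order, attracting to attracting, and extend over fundamental domains.) We may thus assume that $T$ is Morse--Smale, with rotation number $j/q\in(0,1/2)$ in lowest terms and with $2\ell$ periodic orbits.

\textbf{Step 2.} We realize $T$ approximately as a Poncelet map. In polar coordinates $(\rho,\vartheta)$ let
$$\Omega=\{\rho\le1+\e\cos(q\ell\vartheta)\},\qquad \rho_0=\cos(\pi j/q).$$
For small $\e>0$ the domain $\Omega$ is strictly convex and contains the circle $\rho=\rho_0$ in its interior. The chord from $\vartheta$ to $\vartheta'$ is positively tangent to this circle when $\vartheta'-\vartheta=\alpha(\vartheta)+\alpha(\vartheta')$, where
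$$\alpha(\vartheta)=\arccos\frac{\rho_0}{1+\e\cos(q\ell\vartheta)}=\frac{\pi j}{q}+\e\cot\Big(\frac{\pi j}{q}\Big)\cos(q\ell\vartheta)+O(\e^2).$$
The $q$-th iterate of $\vartheta\mapsto\vartheta'$ is therefore
$$\vartheta\mapsto\vartheta+2\pi j+2q\e\cot(\pi j/q)\cos(q\ell\vartheta)+O(\e^2),$$
with the error measured in $C^1$. Hence the Poncelet map is Morse--Smale, with rotation number $j/q$ and $2\ell$ periodic orbits, and it is conjugate to $T$.

Approximate the conjugacy uniformly by a diffeomorphism $\partial M\to\partial\Omega$ and extend this to a diffeomorphism $M\to\Omega$. After identifying $M$ with $\Omega$, no chord tangent to $\rho=\rho_0$ belongs to $D$. By compactness, there is a small interval $(p_1,p_2)\ni\rho_0$ such that no chord in $D$ has its distance $p$ from the origin in $(p_1,p_2)$.

\textbf{Step 3.} The rest is the classical Herglotz--Wiechert computation. Choose a nonzero real $m\in C_c^\infty((p_1,p_2))$ with $\int p\,m(p)\,dp=0$, and put
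$$ f(z)=-\frac1\pi\int_0^\infty\frac{m'(\sqrt{|z|^2+t^2})}{\sqrt{|z|^2+t^2}}\,dt.$$
This function is smooth, radial and supported in $\rho<p_2$. Integration in polar coordinates shows that its Euclidean transform is $Rf=m(p)$. Thus (c) fails.

For small $\delta\neq0$ the metric
$$ g_\delta=(1+\delta\rho^2f(\rho))^2d\rho^2+\rho^2d\vartheta^2$$
is smooth, simple, and Euclidean near $\partial\Omega$. Its curvature $-\frac1{2\rho}\partial_\rho(1+\delta\rho^2f)^{-2}$ does not vanish identically. A geodesic with Clairaut constant $p>0$ turns at $\rho=p$. The angle it sweeps and its length exceed their Euclidean values by
$$ 2\delta p\int_p^\infty\frac{\rho f\,d\rho}{\sqrt{\rho^2-p^2}}=\delta\,p\,m(p)$$
and
$$ 2\delta\int_p^\infty\frac{\rho^3f\,d\rho}{\sqrt{\rho^2-p^2}}=\delta\Big(p^2m(p)+\int_p^\infty t\,m(t)\,dt\Big).$$
For the second identity write $\rho^2=p^2+(\rho^2-p^2)$ and differentiate the second resulting integral in $p$. Both expressions vanish for $p\notin\supp m$. Therefore $d_{g_\delta}=d_{g_0}$ near $D$, and (b) fails. \qed

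\section{Holomorphic first integrals}

Fix a simple metric and orient $M$ compatibly with $\partial M$. Measuring angles from a fixed unit vector field, we write the unit tangent bundle as $SM=M\times\R/2\pi\Z$ with coordinates $(z,\theta)$. Let $X$ be the geodesic vector field and let $V=\partial_\theta$.

\subsection{The space of chords.} Extend $M$ to a slightly larger simple surface $M_1$. We identify $\G$ with the set of oriented geodesics of $M_1$ that meet $M$, and give it the corresponding smooth structure. Its boundary consists of the geodesics tangent to $\partial M$. Near such a geodesic, strict convexity and the Morse lemma give a parameter $t$ along each geodesic $\gamma$, depending smoothly on $\gamma$, in which a defining function of $M$ equals $b(\gamma)-t^2$. Here $db\ne0$ and $\G=\{b\ge0\}$.

The projection $SM\to\G$ has smooth local sections, given near $\partial\G$ by $t=0$. We may therefore identify $C^\infty(\G)$ with $\{u\in C^\infty(SM):Xu=0\}$, with equivalent $C^l$ norms.

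\begin{lemma}\label{time}
Let $\psi\in C^\infty([0,1])$ be real, constant near each endpoint, and satisfy $|\psi'|<1$. Then $\tau=s-\psi(r)$ is a smooth function $\G\to\R/2\Z$, and $V\tau>0$ on $SM$.
\end{lemma}

\begin{proof}
In the interior of $\G$ the functions $x,y$ are smooth. Rotating a geodesic about one of its points $z$ produces a Jacobi field that vanishes only at $z$. It points to the left after $z$ and to the right before $z$. Hence $Vx,Vy\ge0$, and each is positive unless $z$ is the corresponding endpoint. It follows that $V\tau=(1+\psi')Vx+(1-\psi')Vy>0$.

Near $\partial\G$ the endpoints correspond to $t=\pm\sqrt b$. Thus $s$ is a smooth even function of $\sqrt b$, and so a smooth function of $b$ by Whitney's theorem. A geodesic leaving $\partial M$ at a small angle $\alpha$ returns after boundary length $2\alpha/k+O(\alpha^2)$, where $k>0$ is the curvature of $\partial M$. This gives $Vs>0$ at tangent vectors as well.
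\end{proof}

\subsection{Fourier modes.} For $u\in C^\infty(SM)$ write
$$u=\sum_k u_k(z)e^{ik\theta},\qquad P_Nu=\sum_{k\le N}u_k(z)e^{ik\theta}.$$
We call $u$ \emph{holomorphic} if $P_{-1}u=0$. It then extends holomorphically in $\theta$ to $\im\theta>0$, smoothly up to the real axis. Let $\A\subset C^\infty(\G)$ be the algebra of holomorphic first integrals.

We need the existence of holomorphic integrating factors (\cite{su}, \cite[Chapter 10]{psu}; see also \cite{bp}):
\begin{quote}
On a simple surface, if $F\in C^\infty(SM)$ has only the modes $-1,0,1$, then $Xv=F$ has a holomorphic solution $v\in C^\infty(SM)$.
\end{quote}
By the open mapping theorem for Fr\'echet spaces, for each $l$ there is an $l'$ such that $v$ can be chosen with $\|v\|_{C^l}\le C\|F\|_{C^{l'}}$.

\begin{lemma}\label{alg}
\begin{enumerate}
\item[(i)] For each $l$ there are $m,C$ such that for every $u\in C^\infty(\G)$ some $G\in\A$ satisfies $\|u-G\|_{C^l}\le C\|P_{-1}u\|_{H^m(SM)}$.
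\item[(ii)] $\A$ separates the points of $\G$. If $a=(a_1,a_2)$ are coordinates centered at a point of $\G$, there is $Z\in\A^2$ with $Z=a+O(|a|^2)$.
\item[(iii)] There is a nowhere vanishing $\xi\in\A$ with $\xi_0=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The operator $X$ shifts modes by $\pm1$. Hence $F=X(u-P_{-1}u)=-XP_{-1}u$ has only the modes $-1$ and $0$. Take $v$ as above and $G=u-P_{-1}u-v$.

(ii) Let $\varphi\in C^\infty(\G)$ and $n\ge1$. For $k<0$ the phase $\pi ns-k\theta$ has $\theta$-derivative at least $c(n+|k|)$, by Lemma \ref{time}. Repeated integration by parts shows that $P_{-1}(\varphi e^{i\pi ns})\to0$ in $C^\infty$ as $n\to\infty$. By (i), there are $G_n\in\A$ with $G_n-\varphi e^{i\pi ns}\to0$ in $C^1$. Taking $\varphi$ equal to $0$ at one point and $1$ at another separates them. Taking $\varphi=a_1$ and $\varphi=a_2$ near the given point yields two elements of $\A$ with independent differentials there. An affine change in $\C^2$ gives $Z$.

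(iii) The function $X\theta$ is linear in the velocity, so it has only the modes $\pm1$. Take a holomorphic $v$ with $Xv=-iX\theta$ and put $\xi=e^{i\theta+v}$.
\end{proof}

\section{Proof of Theorem \ref{thm2} and of sufficiency in Theorem \ref{thm1}}

Call a distribution $\mu$ on $\G$ \emph{admissible} if there are $N,m,C$ with
\begin{equation}\label{adm}
|\langle\mu,u\rangle|\le C\|P_Nu\|_{H^m(SM)}\qquad\mbox{for all } u\in C^\infty(\G).
\end{equation}

\begin{prop}\label{main}
The support of an admissible distribution is a union of monotone curves. In particular, an admissible distribution that vanishes near a blocking set is zero.
\end{prop}

The second sentence follows from the first and Lemma \ref{loop}. For the first we need a lemma in one variable, proved in \S\ref{app:sub}.

\begin{lemma}\label{sub}
For each $c\in(0,1/2)$ there is $c'>0$ with the following property. Suppose that $\Psi$ is subharmonic on $\C$, that $\Psi(\sigma)\le(\re\sigma)_-^2$ for $|\sigma|\le2$, and that $\Psi(\sigma)\le-c$ for $|\sigma-i|\le c$. Then $\Psi(\sigma)\le-c'$ for $|\sigma|\le c'$. The same holds with $(\re\sigma)_+^2$ in place of $(\re\sigma)_-^2$.
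\end{lemma}

\subsection{Proof of Proposition \ref{main}}
Let $S=\supp\mu$ and let $\tau$ be as in Lemma \ref{time}. In Steps 1--4 we show that \emph{the restriction of $\tau$ to $S$ has no local maximum or minimum}, strict or not. Step 5 deduces the proposition.

\textbf{Step 1. Test functions.} We may assume $N,m\ge1$. We have
$$\|P_Nu\|_{L^2}^2\le C\sup_{k\le N}\|u_k\|_{L^\infty}\,\|u\|_{H^1},\qquad \|P_Nu\|_{H^m}^2\le C\|P_Nu\|_{L^2}\|u\|_{H^{2m}}.$$
So \eqref{adm} implies
\begin{equation}\label{adm2}
|\langle\mu,u\rangle|\le C\Big(\sup_{k\le N}\|u_k\|_{L^\infty}\Big)^{1/4}\|u\|_{C^{2m}}^{3/4}.
\end{equation}

Suppose that $\tau|_S$ has a local maximum at $\gamma_0\in S$. Since $d\tau\ne0$, there are coordinates $a=(a_1,a_2)$ centered at $\gamma_0$ with $a_1=\tau-\tau(\gamma_0)$. Near $\gamma_0$ we have $S\subset\{a_1\le0\}$. Along all geodesics near $\gamma_0$ we have
$$Va_1\ge c_0>0,\qquad |Va|\le C_0.$$
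Take $Z$ from Lemma \ref{alg}(ii). If $\gamma_0\in\partial\G$, extend $a$ and $Z$ smoothly across $\partial\G$, and regard $\mu$ as a distribution supported in $\G$.

For a small $h>0$, to be fixed in Step 4, put $b=a/h$ and $w=Z/h$. Then $w(0)=0$, and $w=b+O(h)$ in $C^1$ on $|b|\le2$. Let $\chi\in C_c^\infty(\{|b|<1\})$ equal $1$ for $|b|\le1/2$. For $\lambda\ge1$ and $\zeta\in\C^2$ define
$$Q=2\zeta\cdot w-w^2,\qquad u=\chi(b)e^{\lambda Q},\qquad F_\lambda(\zeta)=\langle\mu,u\rangle.$$
The function $F_\lambda$ is entire. We estimate it for $|\zeta_1|\le2$, $|\zeta_2|\le1$. In what follows only the constants marked $C_h$ depend on $h$, and no constant depends on $\lambda$ or $\zeta$.

\textbf{Step 2. A bound from the support.} We may insert a cutoff to $\{b_1\le h\}$ without changing $F_\lambda$. On that set, for $|b|\le1$,
$$\re Q=2\re\zeta\cdot b-|b|^2+O(h)\le(\re\zeta_1)_-^2+C(h+|\zeta_2|).$$
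Since $\mu$ has finite order, derivatives cost only $C_h$ times a power of $\lambda$. For $\lambda\ge\lambda_0(h)$ we obtain
\begin{equation}\label{b1}
\lambda^{-1}\log|F_\lambda(\zeta)|\le(\re\zeta_1)_-^2+C(h+|\zeta_2|).
\end{equation}

\textbf{Step 3. A gain near $\zeta=(i,0)$.} Put $\e=c_0/C_0^2$ and $\eta=h+|\zeta_1-i|+|\zeta_2|$. Consider $(z,\theta)\in SM$ with $|b(z,\theta)|\le1$, and let $0\le t\le\e$. Taylor's formula for the holomorphic extension of $Z$ gives
$$w(z,\theta+iht)=b(z,\theta)+it\,Va(z,\theta)+O(h).$$
Consequently
\begin{equation}\label{phase}
\re Q(z,\theta+iht)\le-|b|^2+C_0^2t^2-2c_0t+C\eta\le-|b|^2-c_0t+C\eta.
\end{equation}
At $t=0$ this yields $\|u\|_{C^{2m}}\le C_h\lambda^{2m}e^{C\eta\lambda}$.

Choose a smooth $\chi_1(t)$ equal to $1$ for $t\le\e/2$ and to $0$ for $t\ge\e$, and put $\tilde\chi=\chi(b(z,\theta))\chi_1(t)$. The Cauchy--Riemann equation and integration by parts give
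$$2\pi u_k(z)=-\int_0^\e\!\!\int_0^{2\pi}(\partial_t\tilde\chi-ih\,\partial_\theta\tilde\chi)\,e^{\lambda Q(z,\theta+iht)}\,e^{-ik\theta+kht}\,d\theta\,dt.$$
The integrand vanishes unless $|b|\ge1/2$ or $t\ge\e/2$. The factor $e^{kht}$ is bounded uniformly in $k\le N$. With $\kappa=\min(1/4,c_0\e/2)$, we get from \eqref{phase} that
$$\sup_{k\le N}\|u_k\|_{L^\infty}\le C_he^{(-\kappa+C\eta)\lambda}.$$
By \eqref{adm2}, for $\lambda\ge\lambda_0(h)$,
\begin{equation}\label{b2}
\lambda^{-1}\log|F_\lambda(\zeta)|\le-\kappa/4+C|\zeta_1-i|+C(h+|\zeta_2|).
\end{equation}

\textbf{Step 4. The contradiction.} By \eqref{b1} and \eqref{b2}, Lemma \ref{sub} applies to
$$\Psi(\sigma)=\lambda^{-1}\log|F_\lambda(\sigma,\zeta_2)|-C(h+|\zeta_2|),$$
with constants $c,c'$ that do not depend on $h$. We now fix $h$ small compared to $c'$. Then
\begin{equation}\label{small}
|F_\lambda(\zeta)|\le e^{-c'\lambda/2}
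\end{equation}
for all $\zeta$ in a fixed neighborhood of $0\in\C^2$ and all large $\lambda$.

For a test function $\varphi$ supported close to $b=0$, let
$$\varphi_\lambda(b)=\frac\lambda\pi\int e^{-\lambda(w(b)-w(b'))^2}\varphi(b')\det Dw(b')\,db'.$$
Then $\varphi_\lambda\to\varphi$ in $C^\infty(\{|b|\le1\})$. This is the formula of \cite{bt}, and we recall the reason. For small $h$ we have $\re(w(b)-w(b'))^2\ge|b-b'|^2/2$, so rescaling $b'-b$ by $\sqrt\lambda$ gives uniform convergence. The vector fields dual to $dw_1,dw_2$ commute with $\varphi\mapsto\varphi_\lambda$, by integration by parts, so all derivatives converge too.

If the support of $\varphi$ is small enough, \eqref{small} now gives
$$\langle\mu,\varphi\rangle=\lim_{\lambda\to\infty}\frac\lambda\pi\int F_\lambda(w(b'))\,e^{-\lambda w(b')^2}\varphi(b')\det Dw(b')\,db'=0.$$
This contradicts $\gamma_0\in S$. At a local minimum the only change is that $(\re\zeta_1)_+^2$ appears in \eqref{b1}.

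\textbf{Step 5. Construction of the curves.} Lift $S$ to the strip $\R\times[0,1]$. Let $(s_0,r_0)\in S$ and $s_1>s_0$. The function $s-\psi(r)$ attains its maximum over $S\cap\{s\le s_1\}$. By what we have shown, it does so at a point $(s_1,r_1)$. Hence $\psi(r_1)-\psi(r_0)\le s_1-s_0$.

The functions $\psi$ allowed in Lemma \ref{time} approximate $|r-r_0|$ uniformly. By compactness, $S$ contains a point $(s_1,r_1)$ with $|r_1-r_0|\le|s_1-s_0|$. For $s_1<s_0$ the same follows by minimizing $s+\psi(r)$ over $S\cap\{s\ge s_1\}$.

Iterating in both directions with step $1/n$ gives $1$-Lipschitz polygons through $(s_0,r_0)$ with vertices in $S$. A subsequence converges locally uniformly to a monotone curve in $S$ through $(s_0,r_0)$. \qed

\subsection{Proof of Theorem \ref{thm2}}
By Santal\'o's formula,
\begin{equation}\label{sant}
\int_\G(Rf)\,u\,d\omega=\int_{SM}fu=2\pi\int_Mfu_0.
\end{equation}
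This also defines $Rf$ when $f$ is a distribution. It shows that $Rf$ is admissible, and Proposition \ref{main} applies.

Now let $g_1,g_2$ induce the same arc length on $\partial M$. We identify their unit vectors at boundary points through the angle they make with $\partial M$. This identification is a rotation in each fibre, so it preserves holomorphic functions. For a chord $\gamma=(x,y)$ let $\gamma^-$ and $\gamma^+$ be the initial and final vectors of the $g_1$-geodesic from $x$ to $y$. By the first variation formula, the differential of $d_{g_1}-d_{g_2}$ vanishes at an interior point $\gamma$ exactly when $\gamma^-$ and $\gamma^+$ also belong to a single $g_2$-geodesic.

For each holomorphic first integral $G$ \emph{of $g_2$}, define a continuous function on $\G$ by
$$\mu_G(\gamma)=G(\gamma^+)-G(\gamma^-).$$
These $G$ separate the oriented $g_2$-geodesics, by Lemma \ref{alg}(ii). The discrepancy set is therefore the closure of $\bigcup_G\supp\mu_G$.

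Let $u$ be a smooth first integral \emph{of $g_1$}. Let $\nu$ be the outer normal and let $\mathbf v$ denote the unit vector with angle $\theta$. Each of the maps $\gamma\mapsto\gamma^\pm$ carries the Liouville measure of $g_1$ to the measure $|\langle\mathbf v,\nu\rangle|\,d\theta\,d\ell$ on the outgoing or incoming vectors, where $d\ell$ is arc length. Since $u(\gamma^+)=u(\gamma^-)$,
$$\int_\G\mu_G\,u\,d\omega=\int_{\partial M}\int_0^{2\pi}G\,u\,\langle\mathbf v,\nu\rangle\,d\theta\,d\ell.$$
The product $G\langle\mathbf v,\nu\rangle$ has only modes $k\ge-1$. The right-hand side therefore depends only on $P_1u$, and it is bounded by $C\|P_1u\|_{H^1(SM)}$. Thus $\mu_G$ is admissible for $g_1$, and its support is a union of monotone curves. By the Arzel\`a--Ascoli theorem, this property passes to the closure of a union. \qed

\subsection{Proof of sufficiency in Theorem \ref{thm1}}
Let $D$ be blocking. Under the hypotheses of (b), the discrepancy set misses $D$. By Theorem \ref{thm2} and Lemma \ref{loop} it is empty. So $d_{g_1}-d_{g_2}$ is constant on $\G$, and it vanishes on $\partial\G$. The theorem of Pestov \& Uhlmann \cite{pu} gives (b).

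If $f$ is a distribution and $Rf=0$ near $D$, then $Rf=0$ by Proposition \ref{main}. The operator $R^*R$ is an elliptic pseudodifferential operator of order $-1$ in the interior of $M_1$ (\cite{pu}, \cite[Chapter 8]{psu}). So $f$, extended by zero, is smooth, and it vanishes by \cite{muk}. \qed

\subsection{Proof of Corollary \ref{cor}}
The arc $\Gamma$ joins the upper left and lower right corners of the rectangle $I\times J$. A monotone curve that meets the rectangle enters through the left or bottom side and leaves through the right or top side, so it meets $\Gamma$. By Theorem \ref{thm2}, the discrepancy set, or $\supp Rf$, misses the rectangle. In the first case $d_{g_1}-d_{g_2}$ is constant on the rectangle and zero on $\Gamma$. \qed

\section{Proof of Theorem \ref{thm3}}

We will approximate plane waves on the unmeasured chords by first integrals that are orthogonal to the range of $R$. The next lemma, proved in \S\ref{app:jack}, controls the cost.

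\begin{lemma}\label{jack}
Let $e\in C_c^\infty(\R^2;\C^2)$ satisfy $\|De\|\le1/10$, let $\varphi\in C_c^\infty(\R^2)$, and let $K>0$. There is $C$ such that for all $\Lambda\ge1$ and all $k\in\R^2$ with $|k|\le\Lambda$, some function $E$, holomorphic near the ball $\{|\zeta|\le K\}\subset\C^2$, satisfies $|E|\le Ce^{C\Lambda}$ on this ball and
$$|E(p+e(p))-\varphi(p)\exp(ik\cdot p)|\le C\Lambda^{-2}$$
for all $p\in\R^2$ with $|p+e(p)|\le K$.
\end{lemma}

\textbf{Step 1.} The geodesics of $M_1$ that meet its interior form an open annulus. We embed it in $\R^2$ and write $p$ for the resulting coordinates. Let $B=\G\setminus W$, and let $B'$ be a compact neighborhood of $B$ in $\G$ that misses $D$.

We claim that $\A$ is dense in $C^\infty(\G)$ for the seminorm $\max_{B'}(|u|+|du|)$. A functional that is continuous for this seminorm is a distribution supported in $B'$. If it annihilates $\A$, it is admissible by Lemma \ref{alg}(i), and hence zero by Proposition \ref{main}. The claim follows from the Hahn--Banach theorem.

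Choose $\beta\in\A^2$ close to $p$ in this seminorm. Multiply $\beta-p$ by a fixed cutoff that equals $1$ on $B$ and is supported in $B'$, and apply a fixed extension operator. This gives
$$\beta=p+e(p)\quad\mbox{on }B,\qquad e\in C_c^\infty(\R^2;\C^2),\qquad\|De\|\le1/10.$$

\textbf{Step 2.} Take $\xi$ from Lemma \ref{alg}(iii). Apply Lemma \ref{jack} with $K=\max_\G|\beta|$ and with $\varphi$ an extension of $1/\xi$. By the maximum principle, the extension of $\beta$ to $\im\theta>0$ stays in the ball of radius $K$. Hence $E(\beta)\in\A$, and $\xi E(\beta)$ has vanishing zeroth mode. By \eqref{sant},
$$\int_\G(Rf)\,\xi E(\beta)\,d\omega=0.$$
The difference $\xi E(\beta)-\exp(ik\cdot p)$ is $O(\Lambda^{-2})$ on $B$ and $O(e^{C\Lambda})$ on $W$.

Normalize $\|f\|_{L^2}=1$ and put $\delta=\|Rf\|_{L^2(W)}$. Let $U$ be the density of $(Rf)\,d\omega$ with respect to $dp$, extended by zero to $\R^2$. We have shown that
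\begin{equation}\label{low}
|\widehat U(k)|\le Ce^{C\Lambda}\delta+C\Lambda^{-2}\qquad\mbox{for }|k|\le\Lambda.
\end{equation}

\textbf{Step 3.} We use the standard estimates for complete data (see \cite{as} and \cite[Chapter 8]{psu}). With $f$ extended by zero to $M_1$, they read
\begin{equation}\label{full}
\|U\|_{H^{1/2}(\R^2)}\le C\|f\|_{L^2},\qquad\|f\|_{H^{-1/2}(M_1)}\le C\|U\|_{L^2}.
\end{equation}
The second follows from G\aa rding's inequality for $R^*R$, since injectivity removes the lower order term.

Let $A=\|f\|_{H^1(M)}\ge1$. Then $f$ has a compactly supported extension to $M_1$ whose $H^{1/2}$ norm is at most $CA^{1/2}$. Pairing it with the extension by zero gives $\|f\|_{H^{-1/2}}\ge cA^{-1/2}$. Splitting the Fourier transform of $U$ at $|k|=\Lambda$ and using \eqref{low} and \eqref{full}, we find
$$cA^{-1/2}\le\|U\|_{L^2}\le C\Lambda e^{C\Lambda}\delta+C\Lambda^{-1/2}.$$
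If $\Lambda$ is a sufficiently large multiple of $A$, the last term can be absorbed. Therefore $\delta\ge ce^{-CA}$. Since $A\le1+\|\nabla f\|_{L^2}$, the theorem follows. \qed

\section{A remark on generalizations}

Let $F\in C^\infty(SM)$ have only finitely many negative modes. By Santal\'o's formula its X-ray transform is admissible. So if this transform vanishes near a blocking set, it vanishes identically. This covers symmetric tensor fields of every order.

It also covers the attenuated transform of emission tomography, with any smooth attenuation $\alpha$. If $v$ is holomorphic and $Xv=\alpha$, then
$$\int_\gamma\exp\Big(\int_0^t\alpha\Big)f\,dt=e^{-v(\gamma^-)}R(e^vf)(\gamma).$$
Together with injectivity for complete data \cite{su}, this shows that attenuated data near a blocking set determine every smooth $f$.

We have not determined whether the assumption on the boundary arc length can be dropped from Theorem \ref{thm1}(b).

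\section{Appendix}

\subsection{Proof of Lemma \ref{loop}}\label{app:loop}
If a loop $r=\varrho(s)$ misses $D$, then so does $r=(1-\e)\varrho(s)$ for small $\e$. The latter is the graph of an orientation-preserving homeomorphism.

Conversely, such a graph lifts to $r=\varrho(s)$, where $\varrho:\R\to\R$ is $1$-Lipschitz and $2$-periodic. The reflections $r\mapsto-r$ and $r\mapsto2-r$ preserve the lift of a symmetric set. So if the graph misses $D$, then the loop $r=\operatorname{dist}(\varrho(s),2\Z)$ misses $D$.

Finally, let a closed set contain a monotone curve. Take the pointwise supremum of all $1$-Lipschitz functions whose graphs lie in the lift of the set. It is $1$-Lipschitz and $2$-periodic, and its graph lies in the lift because the set is closed. \qed

\subsection{Proof of Lemma \ref{sub}}\label{app:sub}
Let $\Theta$ be the harmonic measure of the segment $i[1-c,1+c]$ in the half-disc $\{|\sigma|<2,\ \re\sigma>0\}$. By the maximum principle, $\Psi\le-c\,\Theta$ there. By Hopf's lemma, $c\,\Theta\ge c''\re\sigma$ near $0$ for some $c''>0$. On a small circle $|\sigma|=\delta$ we thus have
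$$\Psi\le-c''(\re\sigma)_++(\re\sigma)_-^2.$$
The right-hand side has mean $-c''\delta/\pi+\delta^2/4$, which is negative for small $\delta$. Its Poisson integral majorizes $\Psi$, depends only on $c$, and is negative near $0$. The last assertion follows by reflection in the imaginary axis. \qed

\subsection{Proof of Lemma \ref{jack}}\label{app:jack}
Put $Y(p)=p+e(p)$. The map $(p,q)\mapsto\zeta=Y(p)+iq$ is a diffeomorphism $\R^2\times\R^2\to\C^2$. We work on the ball $|\zeta|<K+2$. For a large constant $L$ define
$$\Psi(\zeta)=\sup_{p_0,\mathbf n}\Big\{\mathbf n\cdot\im\big[DY(p_0)^{-1}(\zeta-Y(p_0))\big]-L\re(\zeta-Y(p_0))^2\Big\}.$$
Here $\mathbf n$ ranges over real unit vectors, and $p_0$ ranges over a compact set containing the $p$-coordinates of all points of the ball. Each function in braces is pluriharmonic, so $\Psi$ is plurisubharmonic and locally Lipschitz.

At $\zeta=Y(p)$ the first term is $O(|p-p_0|^2)$, while $\re(Y(p)-Y(p_0))^2\ge|p-p_0|^2/2$. So $\Psi\le0$ on $\{q=0\}$ if $L$ is large. Choosing $p_0=p$ gives a lower bound at $\zeta=Y(p)+iq$. On the ball we obtain
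$$|q|/2\le\Psi\le C|q|.$$

The surface $\{q=0\}$ is totally real. Hence $\varphi$ and $p$ have smooth extensions $\tilde\varphi$ and $\tilde p$ from it whose $\bar\partial$ is $O(|q|^5)$. Put $E_0=\tilde\varphi\exp(ik\cdot\tilde p)$. Since $|\im\tilde p|\le C_1|q|$, the weight $\phi=2(C_1+1)\Lambda\Psi$ satisfies
$$|\bar\partial E_0|\,e^{-\phi}\le C\Lambda|q|^5e^{-\Lambda|q|}\le C\Lambda^{-4}.$$
H\"ormander's $L^2$ estimate \cite[Theorem 4.4.2]{hor2}, whose constant on a ball does not depend on the plurisubharmonic weight, gives a function $v$ with
$$\bar\partial v=\bar\partial E_0,\qquad\|ve^{-\phi}\|_{L^2}\le C\Lambda^{-4}.$$
For $|\zeta|\le K$ let $B_\zeta$ be the ball of radius $1/\Lambda$ about $\zeta$. The oscillation of $\phi$ on $B_\zeta$ is bounded, so the interior estimate for $\bar\partial$ gives
$$|v(\zeta)|\le C\Lambda^2\|v\|_{L^2(B_\zeta)}+C\Lambda^{-1}\sup_{B_\zeta}|\bar\partial v|\le C\Lambda^{-2}e^{\phi(\zeta)}.$$
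Since $\phi=0$ on $\{q=0\}$ and $\phi\le C\Lambda$ on the ball, $E=E_0-v$ has the required properties. \qed

\end{document}
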